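# Multicolor Ramsey Bounds Tight up to a Cube Root via Inner Product Labels

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $r$-color Ramsey number $R_r(k)$ is the least $n$ for which every $r$-coloring of the edges of $K_n$ has a monochromatic $K_k$. The Erdős–Szekeres argument gives $R_r(k)\le 2r^{(k-2)r}$. We prove that
$$R_r(k)>\left(\frac{r^{1/3}}{512\,(k-2)\log^3 r}\right)^{(k-2)r}.$$
Hence for every fixed $k$, and more generally for $k\le r^{o(1)}$, the Erdős–Szekeres bound is tight up to a cube root. The recent theorem of Yang and Mao determines $\log R_r(k)$ up to a factor of $80$, or $20$ when $k$ is large. In our range of $k$ the factor drops to $3$.

The main new ingredient is a labeling of pairs of lattice points by a modified inner product. Positive definiteness then forces the cliques of each main color to be affinely independent in $\mathbb R^{k-2}$. A second ingredient, based on online prediction, covers the remaining edges with a negligible number of triangle-free colors.

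## 1 Introduction

A Ramsey coloring has to meet two opposing demands. Every pair of vertices must be joined in at least one of $r$ graphs, and none of these graphs may contain a large clique. Narang and Tang [NT26] studied OR constraints of the first kind, and used positive semidefinite certificates to bound the structures satisfying them from above. We use positive definiteness in the other direction, to certify that the color classes of a very large coloring have small cliques.

Let $R_r(k)$ be the least $n$ such that every $r$-coloring of $E(K_n)$ contains a monochromatic $K_k$. By a theorem of Erdős, McEliece and Taylor [EMT71], $R_r(k)-1$ is the maximum of $\alpha(G_1\boxtimes\cdots\boxtimes G_r)$ over graphs with $\alpha(G_i)<k$. The growth of $R_r(k)$ in $r$ is therefore the tensorization problem for the independence number, parallel to the one treated in [NT26] for the Schrijver number.

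The argument of Erdős and Szekeres [ES35] gives
$$R_r(k)\le 2r^{(k-2)r}. \tag{1}$$
For large $k$, Balister et al. [BBC+26] proved $R_r(k)\le e^{-\delta k}r^{rk}$ with $\delta=\Omega(r^{-12})$. The dependence of $\delta$ on $r$ was improved in [NT26], and then by Jo [Jo26] and by Yang and Mao [YM26a]. These results do not change the leading term of the logarithm of (1) as $r\to\infty$.

For decades the best lower bounds had the form $2^{\Omega(rk)}$ [Abb72]. In 2026, OpenAI [Ope26] proved $R_r(3)\ge r^{(1/3-o(1))r}$, and Steiner [Ste26] obtained superexponential bounds for all odd cycles. Yang and Mao [YM26b] then showed that $R_r(k)>r^{rk/80}$ for all $r\ge2$ and $k\ge3$. For $k\ge2^{16}$ and $r\ge2^{20}k$ they obtain $(r/k)^{rk/20}$. So $\log R_r(k)$ has order $rk\log r$, and the question becomes how close (1) is to the truth.

Our main result is that each unit of clique size is worth a factor of at least $r^{1/3-o(1)}$ per color. All logarithms are to base two.

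**Theorem 1.1.** *For all $r\ge2$ and $k\ge3$,*
$$R_r(k)>\left(\frac{r^{1/3}}{512\,(k-2)\log^3 r}\right)^{(k-2)r}.$$

At $k=3$ this recovers the exponent of [Ope26]. For every fixed $k\ge4$ it improves the bounds above as $r\to\infty$. It also does so for $k=r^\theta$ with $\theta\le0.29$. The theorem extends to the off-diagonal numbers $R(k_1,\dots,k_r)$, in which $K_{k_i}$ is forbidden in color $i$.

**Corollary 1.2.** *Let $r\to\infty$ and $3\le k_1,\dots,k_r\le r^{o(1)}$, and put $N=\sum_i(k_i-2)$. Then*
$$\left(\tfrac13-o(1)\right)N\log r\ \le\ \log R(k_1,\dots,k_r)\ \le\ N\log r+1 .$$

**Remark 1.3.** We do not determine the constant, which lies between $1/3$ and $1$. Theorem 1.1 also says nothing f or $k\ge r^{1/3}$. That range includes the case of fixed $r$ and $k\to\infty$ treated in [BBC+26, NT26], and there [YM26b] remains the best lower bound we know for large $r$.

### 1.1 The Inner Product Label and an Outline of the Proof

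Fix $d\ge1$ and $X=2^\kappa$. For $u,v\in[X]^d$, write $u\prec_j v$ if $u$ and $v$ agree in their first $j-1$ coordinates and $u_j<v_j$. We want to label such pairs, using few labels, so that a set of points with consistent labels is affinely independent.

The inner product $\langle u,v\rangle$ is a first attempt. It takes at most $dX^2$ values. If each $u\in S$ has a constant inner product with the points of $T$, then the directions of $S$ are orthogonal to those of $T$. However, the two affine hulls may still meet. For example, $u=(3,3)$ has inner product $18$ with both $(4,2)$ and $(5,1)$, and the three points are collinear.

Subtracting a large multiple of $v_j-u_j$ would separate the hulls, but a fixed multiplier costs another factor of $X$ in the number of labels. We therefore let the multiplier depend on the scale of $v_j-u_j$. For $u\prec_j v$, put $\sigma=\lfloor\log(v_j-u_j)\rfloor$ and define
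$$\lambda(u,v)=\Big(\sigma,\ \ \langle u,v\rangle-\frac{dX^2}{2^\sigma}\,(v_j-u_j)\Big). \tag{2}$$

**Lemma 1.4.** *The label $\lambda$ takes at most $2\kappa dX^2$ values. Let $S,T\subseteq[X]^d$ be nonempty and affinely independent, and suppose that there are $j\in[d]$ and $h\in[X]$ such that*

1. *$u\prec_j v$ and $u_j=h$ for all $u\in S$ and $v\in T$;*
2. *for each $u\in S$, the label $\lambda(u,v)$ is the same for all $v\in T$.*

*Then $S\cup T$ is affinely independent.*

The common label in condition 2 may depend on $u$ in an arbitrary way. This freedom is what allows us to color every edge.

**Row colors.** The vertices are binary arrays, and we follow the scheme of successive deletions in [YM26b], which builds on [Ope26]. Each row has its own colors. For each such color $c$, the row encodes a point $w_c(x)\in[X]^d$, where $d=k-2$.

Suppose that $x$ and $y$ first differ in this row. Then $x$ guesses the label $\lambda(w_c(x),w_c(y))$ for many colors $c$, and a correct guess gives the edge color $c$. In [YM26b] the labels are random, and a first moment argument allows $d\approx k/2$. Lemma 1.4 allows $d=k-2$. A rank argument over finite fields plays a similar role in the constructions of Bradač [Bra26]. Ours needs the reals, because a nonzero vector must not be orthogonal to itself.

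**Track colors.** The guesses of $x$ are a function of a few bits from its later rows. By the saturated matrix argument of Alon, Ben-Eliezer, Shangguan and Tamo [ABST20], all guesses fail only if those bits lie in a short list.

As in [YM26b], the failed edges receive extra colors that are reused in every row. Their construction needs as many extra colors for a pair as there are entries in the list. We need only logarithmically many. The reason is that the bits of a list entry can be predicted one at a time with few mistakes, by the halving algorithm of online learning [BF72, Lit88].

**The exponent.** About a $1/X$ fraction of a row's colors is available to a given pair, and each guess is right with probability about $1/X^2$. So, up to lower order factors, we need $r\approx X^3$ colors. Each color then contributes a factor of about $X^{k-2}$ to the number of vertices.

### 1.2 Organization of the Paper

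Section 2 proves Lemma 1.4 and the two lemmas on guessing and prediction. Section 3 constructs the coloring and proves Theorem 1.1 and Corollary 1.2. The choice of parameters and the short proof of (1) are in the appendix.

**Notation.** We write $[n]=\{1,\dots,n\}$ and $\mathbb Z_B=\{0,\dots,B-1\}$. The affine hull of $S\subseteq\mathbb R^d$ is $\operatorname{aff}(S)$, and its direction space is the linear span of $S-S$. The distance between two words is their Hamming distance.

## 2 Labels, Guesses and Predictions

### 2.1 Proof of Lemma 1.4

*Proof.* We have $\sigma\in\{0,\dots,\kappa-1\}$ and
$$dX^2\le \frac{dX^2}{2^\sigma}(v_j-u_j)<2dX^2,\qquad 0<\langle u,v\rangle\le dX^2. \tag{3}$$
So the second entry of (2) is an integer in $(-2dX^2,0]$, and there are at most $2\kappa dX^2$ labels.

Now let $S$ and $T$ be as in the lemma. By condition 1, $\sigma$ depends only on $v\in T$. By condition 2, it is the same for all $v\in T$. Put $M=dX^2/2^\sigma$, and for $z,z'\in\mathbb R^d$ define
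$$\phi(z,z')=\langle z,z'\rangle-M(z'_j-h).$$
Condition 2 gives $\phi(u,v)=\phi(u,v')$ for $u\in S$ and $v,v'\in T$. Since $\phi$ is affine in each argument, it follows that
$$\phi(z,z')=\phi(z,z'')\qquad\text{for all } z\in\operatorname{aff}(S)\text{ and } z',z''\in\operatorname{aff}(T). \tag{4}$$

Subtracting two instances of (4) with different $z$ shows that the direction spaces of $S$ and $T$ are orthogonal. In particular, they meet only in $0$.

Next, suppose that some $z$ lies in both hulls. Then $z_j=h$, because $z\in\operatorname{aff}(S)$. For any $v\in T$, equations (4) and (3) give
$$\|z\|^2=\phi(z,z)=\phi(z,v)\le\langle z,v\rangle-dX^2 .$$
This is impossible, since
$$\langle z,v\rangle-\|z\|^2=\tfrac14\|v\|^2-\big\|z-\tfrac12v\big\|^2\le\tfrac14dX^2 .$$

The hulls are therefore disjoint and have linearly independent direction spaces. Hence
$$\dim\operatorname{aff}(S\cup T)=(|S|-1)+(|T|-1)+1=|S\cup T|-1 .\qquad\square$$

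### 2.2 Guessing and Predicting

The first lemma is a form of the saturated matrix argument of [ABST20]; see also [YM26b, Lemma 3.2].

**Lemma 2.1.** *Let $Q\ge2$, $b\ge1$ and $p\ge2Qb$ be integers. There is a map $f:\{0,1\}^b\to[Q]^p$ such that for every $\alpha\in[Q]^p$ the list*
$$\mathcal E(\alpha)=\{U\in\{0,1\}^b:\ f(U)_s\ne\alpha_s\text{ for all }s\in[p]\}$$
*has fewer than $Q^2$ elements.*

*Proof.* Choose the values of $f$ independently and uniformly at random, and put $J=Q^2$. A given set of $J$ strings lies in a given list with probability $(1-1/Q)^{pJ}\le e^{-pJ/Q}$. Since $2^b\le e^{p/(2Q)}$, the probability that some list has at least $J$ elements is at most
$$Q^p\,2^{bJ}e^{-pJ/Q}\le Q^pe^{-pJ/(2Q)}=e^{p(\ln Q-Q/2)}<1 .\qquad\square$$

Let $\mathcal E\subseteq\{0,1\}^b$ and $U\in\mathcal E$. Consider the strings of $\mathcal E$ that begin with $U_1\cdots U_{n-1}$. The *prediction* for $U_n$ is their most common $n$-th bit, with ties resolved to $0$. Thus the prediction depends only on $\mathcal E$ and on the earlier bits of $U$. We call $n$ a *mistake* of $U$ in $\mathcal E$ if the prediction differs from $U_n$. The next lemma is the standard bound for the halving algorithm [BF72, Lit88].

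**Lemma 2.2.** *Every $U\in\mathcal E$ has at most $\log|\mathcal E|$ mistakes in $\mathcal E$.*

*Proof.* Read $U$ from left to right, and keep the strings of $\mathcal E$ that agree with it so far. Each mistake discards at least half of them, and $U$ is never discarded. $\square$

## 3 The Coloring

Fix integers $d\ge1$ and $\kappa\ge8$, and set
$$X=2^\kappa,\qquad Q=2\kappa dX^2,\qquad m=\lceil4\log Q\rceil,\qquad H=md\kappa^2. \tag{5}$$

**Proposition 3.1.** *Let $p\ge2QmH$ be an integer and let $t=\kappa p$. There is an edge coloring of a complete graph on at least $(X/32)^{dHXt}$ vertices that uses at most $(\kappa+1)HXp$ colors and has no monochromatic $K_{d+2}$.*

Throughout this section we identify the labels (2) with elements of $[Q]$. We also fix a map $f$ given by Lemma 2.1 with $b=mH$.

### 3.1 Vertices and Colors

For each $a\in[X]$, choose a code $\mathcal C_a\subseteq[a]^t$ whose words have pairwise distance at least $p$. Each word is within distance $p-1$ of at most $2^tX^p=4^t$ words, so the greedy algorithm gives a nonempty code of size at least $(a/4)^t$. After discarding fewer than half of its words, we may assume that
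$$|\mathcal C_a|=2^{b_a}\ge(a/8)^t$$
for an integer $b_a\ge0$. Put $B=d\sum_{a}b_a$. Since $X!\ge(X/e)^X$ and $8e<32$, we have
$$dXt(\kappa-5)\le B\le dXt\kappa. \tag{6}$$
In particular, $B\ge t\ge mH$.

A *row* is a string of $B$ bits. It is cut into consecutive *fields* indexed by $(j,h)\in[d]\times[X]$ in lexicographic order. Field $(j,h)$ has $b_{X-h+1}$ bits, possibly none. Through a fixed bijection, its content names a word of $\mathcal C_{X-h+1}$.

A *vertex* is a sequence of $H$ rows. By (6), the number of vertices is
$$2^{HB}\ge(X/32)^{dHXt}.$$
Its bits occupy the *positions* $(i,n)\in[H]\times\mathbb Z_B$, which we order row by row. Two distinct vertices *split* at the first position where they differ.

**Row colors.** The colors of row $i$ are the triples $(i,\tau,a)$ with $\tau\in[t]$ and $a\in[X]$.

Given a vertex $x$ and indices $i,j,\tau$, we empty the sequence $1,2,\dots,X$ in $X$ steps. At step $h$ there are $X-h+1$ entries left. We read the $\tau$-th letter of the word in field $(j,h)$ of row $i$, and delete the entry whose rank among those left equals this letter. For $c=(i,\tau,a)$, let $w_c(x)_j$ be the step at which $a$ is deleted. This defines a point $w_c(x)\in[X]^d$.

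The first $j-1$ coordinates of $w_c(x)$ are determined by the fields before $(j,1)$. Whether $w_c(x)_j=h$ is determined by the fields up to and including $(j,h)$.

**Fact 3.2.** *Suppose that $x$ and $y$ split inside field $(j,h)$ of row $i$. Then there are distinct colors $c_1(x,y),\dots,c_p(x,y)$ of row $i$, each of which satisfies*
$$w_c(x)\prec_j w_c(y)\qquad\text{and}\qquad w_c(x)_j=h .$$
*These colors depend only on the bits of $x$ and $y$ up to the end of that field.*

*Proof.* The two words in this field differ in at least $p$ letters. Take the first $p$ such indices $\tau$. For each of them, $x$ and $y$ have made the same deletions before step $h$, and they delete different entries at step $h$. If $x$ deletes $a$, then $y$ deletes $a$ at a later step. So $c=(i,\tau,a)$ has the required property. $\square$

**Track colors.** For $(z,\mu)\in\mathbb Z_B\times[m]$, the *track* $(z,\mu)$ is the set of positions
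$$\{(i,\ z+\mu i\bmod B):\ i\in[H]\}.$$
Each track is also a color. A track has one position in each row, and each position lies on exactly $m$ tracks, one for each $\mu$.

Two distinct tracks share at most one position. Indeed, if they share a position then their parameters $\mu$ and $\mu'$ differ. If they met in two rows $i\neq i'$, then $B$ would divide $(\mu-\mu')(i-i')$, which is nonzero and smaller than $mH\le B$ in absolute value.

By (5) and (6), the total number of colors is
$$HXt+mB\le HXt+md\kappa Xt=HXt\Big(1+\frac1\kappa\Big)=(\kappa+1)HXp .$$

### 3.2 The Coloring Rule

Let $\pi$ be a position in row $i$. Consider the positions in rows after $i$ that lie on a track through $\pi$. There are $m(H-i)$ of them, and each lies on exactly one track through $\pi$. The *probe* $U_\pi(x)\in\{0,1\}^{mH}$ consists of the bits of $x$ at these positions, in their natural order, padded with zeros at the end.

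Suppose that $x$ and $y$ split at $\pi$. Define $\alpha(x,y)\in[Q]^p$ by
$$\alpha(x,y)_s=\lambda\big(w_c(x),w_c(y)\big),\qquad\text{where } c=c_s(x,y).$$
This vector depends only on the first $i$ rows of $x$ and $y$. We color the edge $xy$ as follows, making any choices arbitrarily.

- **(R1)** If $f(U_\pi(x))_s=\alpha(x,y)_s$ for some $s$, give the edge the color $c_s(x,y)$. The same rule may be applied with $x$ and $y$ exchanged.
- **(R2)** If (R1) applies in neither order, then $U_\pi(x)\in\mathcal E(\alpha(x,y))$ and $U_\pi(y)\in\mathcal E(\alpha(y,x))$. Give the edge the color of a track through $\pi$ on which neither probe has a mistake in its list.

The track in (R2) exists. By Lemmas 2.1 and 2.2, the two probes together have fewer than $4\log Q\le m$ mistakes, and each mistake rules out at most one of the $m$ tracks through $\pi$. Thus every edge receives a color.

### 3.3 Proof of Proposition 3.1

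It remains to bound the cliques of each color.

**Lemma 3.3.** *Let $c$ be a row color and let $K$ be a clique of color $c$. Then the points $w_c(x)$, for $x\in K$, are distinct and affinely independent. In particular, $|K|\le d+1$.*

*Proof.* We use induction on $|K|$, the case $|K|=1$ being trivial. Let $c$ be a color of row $i$. Every pair in $K$ splits in row $i$. Let $(j,h)$ be the first field of that row on which the vertices of $K$ do not all agree, and partition $K$ according to the content of this field.

Whether $w_c(x)_j=h$ depends only on the part containing $x$. An edge between two parts splits inside field $(j,h)$ and has color $c$. So by (R1) and Fact 3.2, exactly one of its ends has $w_c(\cdot)_j=h$. It follows that there are exactly two parts. Let $K_0$ be the part with $w_c(\cdot)_j=h$, and let $K_1$ be the other.

For $x\in K_0$ and $y\in K_1$, the color $c$ is not of the form $c_s(y,x)$, since $w_c(y)_j\ne h$. Hence (R1) was applied in the order $(x,y)$. This means that $w_c(x)\prec_jw_c(y)$, that $c=c_s(x,y)$ for some $s$, and that
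$$\lambda\big(w_c(x),w_c(y)\big)=f(U_\pi(x))_s, \tag{7}$$
where $\pi$ is the position at which $x$ and $y$ split.

Both $\pi$ and $s$ are determined by the bits up to the end of field $(j,h)$, and these bits are constant on each part. So the right side of (7) does not depend on $y\in K_1$.

By induction, $w_c$ is injective on each part, and the sets $S=w_c(K_0)$ and $T=w_c(K_1)$ are affinely independent. They are disjoint and satisfy both conditions of Lemma 1.4. Therefore $S\cup T$ is affinely independent. $\square$

**Lemma 3.4.** *No track color contains a triangle.*

*Proof.* Suppose that some triangle has the color of a track $g$. Let $\pi$ be the first position at which its three vertices do not all agree, and let $i$ be the row of $\pi$. Name the vertices $x,x',y$ so that $x$ and $x'$ agree at $\pi$. Then both $x$ and $x'$ split from $y$ at $\pi$, and they split from each other at a later position $\pi'$.

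By (R2), both $\pi$ and $\pi'$ lie on $g$. So $\pi'$ is in a row after $i$, and it is one of the positions read by the probe $U_\pi$. Moreover, $x$ and $x'$ agree on the first $i$ rows, so $\alpha(x,y)=\alpha(x',y)$.

The probes $U_\pi(x)$ and $U_\pi(x')$ therefore belong to the same list. They agree before the bit taken from $\pi'$, so the prediction for that bit is the same for both. Since they differ in that bit, one of them has a mistake on $g$. This contradicts (R2) for $xy$ or for $x'y$. $\square$

Since $d+2\ge3$, Lemmas 3.3 and 3.4 show that there is no monochromatic $K_{d+2}$. With the counts in Section 3.1, this proves Proposition 3.1. $\square$

### 3.4 Proofs of Theorem 1.1 and Corollary 1.2

The following lemma, proved in the appendix, chooses the parameters.

**Lemma 3.5.** *Let $r\ge2$ and $d\ge1$ satisfy $r^{1/3}>512\,d\log^3r$. Then there are integers $\kappa\ge8$ and $p\ge2QmH$ such that, in the notation of (5) and with $t=\kappa p$,*
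$$X>\frac{r^{1/3}}{4d\log^3r},\qquad(\kappa+1)HXp\le r,\qquad HXt\ge\Big(1-\frac2\kappa\Big)r .$$

*Proof of Theorem 1.1.* Put $d=k-2$. If $r^{1/3}\le512\,d\log^3r$, the claimed bound is at most $1$ and there is nothing to prove. Otherwise, apply Proposition 3.1 with the parameters from Lemma 3.5. We obtain a coloring of $K_n$ with at most $r$ colors and no monochromatic $K_k$, where
$$\log n\ge dHXt(\kappa-5)\ge dr\Big(1-\frac2\kappa\Big)(\kappa-5)\ge dr(\kappa-7).$$
Hence
$$R_r(k)>n\ge\Big(\frac X{128}\Big)^{dr}\ge\left(\frac{r^{1/3}}{512\,d\log^3r}\right)^{dr}.\qquad\square$$

*Proof of Corollary 1.2.* The upper bound is proved in Appendix A.2. For the lower bound, put $K=\max_ik_i$ and group the colors according to the value of $k_i$.

Discard every group with fewer than $r/(K^2\log r)$ colors. There are at most $K$ groups, so the discarded colors contribute at most $r/\log r=o(N)$ to $N$.

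A remaining group has $r'=r^{1-o(1)}$ colors, all with the same value $k\le r^{o(1)}$. Theorem 1.1 gives a coloring for this group on $r^{(1/3-o(1))(k-2)r'}$ vertices, with the error term uniform over the groups.

Now take the lexicographic product of these colorings [Abb72], in which a pair of tuples is colored according to the first coordinate where they differ. The groups use disjoint colors, so every monochromatic clique projects injectively onto a clique of that color in a single factor. The product has $r^{(1/3-o(1))N}$ vertices. $\square$

## 4 Conclusion

We showed that for $k\le r^{o(1)}$,
$$\frac13-o(1)\le\frac{\log R_r(k)}{(k-2)\,r\log r}\le1+o(1).$$
Two questions arise directly from the proof.

The first concerns the number of labels. The construction uses $\lambda$ only through Lemma 1.4, and the exponent $1/3$ reflects the fact that an inner product on $[X]^d$ takes about $X^2$ values.

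**Problem 4.1.** *For fixed $d\ge2$, is there a labeling with $X^{1+o(1)}$ values that satisfies the conclusion of Lemma 1.4, or that otherwise bounds the cliques in Lemma 3.3 by $d+1$?*

A positive answer would raise the exponent from $1/3$ to $1/2$.

The second concerns large $k$. The row colors are $K_k$-free however large $k$ is. The restriction $k<r^{1/3}$ comes from the number of labels and the length of the probes, both of which grow with $k$. We expect that it can be removed.

**Conjecture 4.2.** *As $r\to\infty$, we have $R_r(k)\ge r^{(1/3-o(1))(k-2)r}$ uniformly in $k\ge3$.*

## A Appendix

### A.1 Proof of Lemma 3.5

*Proof.* Write $\Lambda=\log r\ge1$, and let $X=2^\kappa$ be the largest power of two with $X\le r^{1/3}/(2d\Lambda^3)$. Then $X>r^{1/3}/(4d\Lambda^3)$. The hypothesis gives $\kappa\ge8$, and clearly $\kappa\le\Lambda/3$.

We also have $Q=2\kappa dX^2\le r$. Hence $m\le4\Lambda+1\le5\Lambda$, and so $\kappa^2m\le\Lambda^3$. By (5),
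$$2QmH\cdot(\kappa+1)HX=4\kappa^5(\kappa+1)(mdX)^3\le8(\kappa^2mdX)^3\le8(\Lambda^3dX)^3\le r .$$
Therefore the integer
$$p=\left\lfloor\frac{r}{(\kappa+1)HX}\right\rfloor$$
satisfies $p\ge2QmH\ge\kappa$ and $(\kappa+1)HXp\le r<(\kappa+1)HX(p+1)$. Finally,
$$HXt=\kappa HXp\ge\frac{\kappa}{\kappa+1}\cdot\frac p{p+1}\cdot r\ge\Big(1-\frac2\kappa\Big)r .\qquad\square$$

### A.2 The Erdős–Szekeres Bound

We recall why $R(k_1,\dots,k_r)\le2r^N$, where $N=\sum_i(k_i-2)$ and $r\ge2$. This contains (1).

Put $n_0=1$ and $n_{j}=2+r+r^2+\dots+r^{j-1}$ for $j\ge1$. Then $\lceil(n_{j+1}-1)/r\rceil\ge n_j$ and $n_{N+1}\le2r^N$.

Start with $n_{N+1}$ vertices. Repeatedly pick a vertex and pass to its largest monochromatic neighborhood within the current set. This can be done $N+1$ times, and at least one vertex remains. Some color $i$ is used in at least $k_i-1$ of these steps. The vertices picked in those steps, together with a remaining vertex, contain a $K_{k_i}$ in color $i$. $\square$
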